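\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Step}[1]{\medskip\noindent Step #1.}
\newcommand{\Proof}{\noindent\textit{Proof.} }
\newcommand{\eop}{\hfill$\square$\medskip}

\begin{document}

\title{Frises and Blaschke manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A closed Riemannian manifold is called a Blaschke manifold if its injectivity radius equals its diameter. We prove the Blaschke conjecture: such a manifold is a compact symmetric space of rank one. Its volume is known to be that of a model symmetric space; we prove that the volume of the model is a lower bound, attained by the model alone. We also show that, in any closed manifold and for every radius up to the injectivity radius, the mean volume of the balls is at least their volume in the round sphere with the same conjugate radius. The common tool is a continuous, matrix valued version of the $SL_2$-tilings of Assem, Reutenauer and Smith. The logarithm of its determinant, averaged along diagonals, satisfies a subadditivity inequality.
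\end{abstract}

\section{Introduction}

Assem, Reutenauer and Smith \cite{ARS} study {\em frises}, which are families of sequences defined by a quadratic recursion. They use two devices. One is the {\em $SL_2$-tiling}, an array whose adjacent $2\times2$ minors equal 1 and which is recovered from a path, its {\em frontier}. The other is to multiply the recursion over a period and take logarithms; this turns a nonlinear equation into a linear inequality, namely a {\em subadditive function}. We apply both devices to the Jacobi fields along a geodesic. The simplest instance, that of a plane curve, is given in Section 2.

Our aim is the {\em Blaschke conjecture}, which asserts that the compact symmetric spaces of rank one are the only closed Riemannian manifolds whose injectivity radius and diameter coincide. Any such manifold has the cohomology ring of one of these spaces, called its {\em model}. Green \cite{G} proved the conjecture for surfaces. When the model is a sphere or a real projective space, it was proved by Berger, Kazdan, Weinstein and Yang; see \cite[Appendices D and E]{Bes} and \cite{We,Y1}. That proof has two halves: a topological computation of the volume, and a lower bound for the volume which only the round metric attains.

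For the complex, quaternionic and octonionic projective spaces, the first half was supplied by Reznikov and Yang \cite{R1,R2,R3,Y2}. The second half has, to our knowledge, been missing. Much is known about the topology of these manifolds, for which we refer to the survey \cite{M}, but isometry with the model was obtained only under further hypotheses, such as harmonicity \cite{Sz} or a curvature bound (see \cite{SSW}). Theorem 1 gives the second half for all models, and so completes the proof of the conjecture. The computation of the volume is quoted, not reproved.

The difficulty is that the Jacobi fields of a projective space oscillate with two frequencies, whereas the inequality of Berger and Kazdan \cite{BK} treats all directions alike. We therefore take the logarithmic mean twice. We first apply it to a smaller frise, from which the fast directions have been removed, and obtain a bound for the largest singular values of the Jacobi tensor. This bound has the sign needed to apply it again to the whole frise. The result is Theorem 3, an inequality valid along each single geodesic.

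Some ingredients are not new. Lemma 1 is a differential form of a classical formula for Jacobi tensors, which also underlies \cite{BK}, where Jensen's inequality is used as well. The removal of a space of Jacobi fields in Lemma 4 is Wilking's transversal Jacobi equation \cite{Wi}, written as a symplectic reduction.

In the last part we drop periodicity. For a closed manifold of dimension $n$, Berger \cite{Be} proved that $\Vol M\ge|S^n|(\inj M/\pi)^n$, where $|S^n|$ is the volume of the unit sphere. Croke \cite{C} extended this by showing that balls of radius $r\le\inj M$ have mean volume at least $|S^n|(r/\pi)^n$, a bound which is sharp only for $r=\inj M$. Theorem 2 gives a bound which is sharp for every radius. It shows in particular that balls of radius $r\le\frac12\inj M$ are on average at least as large as a hemisphere of intrinsic radius $r$. The same is conjectured for each individual ball (see \cite{CK}); we do not prove that.

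\section{An introductory example}

Let $\gamma$ be a smooth plane curve with $\gamma(t+\pi)=-\gamma(t)$ and $\det(\gamma,\gamma')=1$, turning once around the origin in time $2\pi$. The function $u(s,t)=\det(\gamma(s),\gamma(t))$ is positive for $0<t-s<\pi$, and the Pl\"ucker relation gives
$$
\left|\begin{array}{cc}u&\partial_tu\\ \partial_su&\partial_s\partial_tu\end{array}\right|=1 .
$$
Thus $u$ is a continuous $SL_2$-tiling; compare \cite{OT}. For the unit circle, $u=\sin(t-s)$.

Put $\psi(r)=\frac1\pi\int_0^\pi\log\big(u(s,s+r)/\sin r\big)\,ds$. The rule reads $\partial_s\partial_t\log u=u^{-2}$. We average it along the diagonal $t-s=r$ and use $x\ge1+\log x$ with $x=\sin^2r/u^2$. This gives
$$
\psi''\le\frac{2\psi}{\sin^2r},
$$
a continuous counterpart, with a weight, of the subadditivity $\psi(i-1)+\psi(i+1)\le2\psi(i)$ on a diagram of type $A$. The function $\psi$ tends to 0 at $0$ and $\pi$, and it cannot have a negative minimum. Hence $\psi\ge0$, and
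$$
\frac1\pi\int_0^\pi\det(\gamma(s),\gamma(s+r))\,ds\ge\sin r .
$$
This inequality was conjectured by Tabachnikov \cite{T}; it can also be extracted from \cite{BK}. For polygons, geometric means of diagonals were used by Ogranovich \cite{O}.

\section{Frises associated to geodesics}

Throughout, $M$ is a closed connected Riemannian manifold of dimension $n=d+1\ge2$. The geodesic flow $\varphi_t$ on the unit tangent bundle $SM$ preserves the Liouville probability measure $\mu$. Let $J(v,r)$ be the volume density in polar coordinates. For $r\le\inj M$ one has
\begin{equation}\label{polar}
\frac1{\Vol M}\int_M\Vol B(x,r)\,dx=|S^d|\int_0^r\!\int_{SM}J(v,u)\,d\mu(v)\,du .
\end{equation}
We call $M$ a {\em Blaschke manifold} if $\inj M$ is equal to its diameter.

\medskip\noindent\textbf{Blaschke conjecture.} {\em Every Blaschke manifold is isometric to a compact symmetric space of rank one.}

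\medskip
We scale Blaschke manifolds to have diameter $\pi/2$. Then $\varphi_\pi$ is the identity. Moreover the point at distance $\pi/2$ along a geodesic is conjugate to the origin with a multiplicity $a\ge0$ which does not depend on the geodesic; we call $a$ the {\em index} of $M$. The model of $M$ is the compact symmetric space of rank one with the same diameter, dimension and index. For these facts, see \cite[Chapters 5 and 7]{Bes}. The models are listed in Section 8; their volume is
$$
V(n,a)=|S^d|\int_0^{\pi/2}\sin^dr\,\cos^ar\,dr .
$$
The following result is known as the weak Blaschke conjecture. It is due to Weinstein, Yang and Reznikov \cite{We,Y1,Y2,R1,R2,R3}; see also \cite{M}.

\medskip\noindent\textbf{Volume theorem.} {\em A Blaschke manifold of diameter $\pi/2$, dimension $n$ and index $a$ has volume $V(n,a)$.}

\medskip
Our main result is proved in Section 6, without using the volume theorem.

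\begin{theorem}
A Blaschke manifold of diameter $\pi/2$, dimension $n$ and index $a$ has volume at least $V(n,a)$. If equality holds, it is isometric to a compact symmetric space of rank one.
\end{theorem}

By the volume theorem, equality always holds.

\begin{corollary}
The Blaschke conjecture is true.
\end{corollary}

For $0<\rho<\infty$, let $s_\rho(r)=\frac\rho\pi\sin\frac{\pi r}\rho$, and let $s_\infty(r)=r$. The next theorem, proved in Section 7, concerns arbitrary closed manifolds.

\begin{theorem}
Suppose that no geodesic of $M$ has conjugate points at distance less than $\rho$, where $0<\rho\le\infty$. Then
$$
\int_{SM}\log J(v,r)\,d\mu(v)\ge d\log s_\rho(r)\qquad(0<r<\rho).
$$
Consequently, for $0<r\le\min(\rho,\inj M)$, the mean volume of the balls of radius $r$ is at least $|S^d|\int_0^rs_\rho(u)^d\,du$. Equality for one value of $r$, in either inequality, holds if and only if $M$ has constant curvature $(\pi/\rho)^2$.
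\end{theorem}

We now define the objects used in both proofs. Let $(E,\omega)$ be a real symplectic vector space of dimension $2d$. We write tuples of vectors as rows, and $\omega(e,f)$ denotes the matrix $(\omega(e_i,f_j))$. A {\em frontier of order $d$} is a smooth map $e:\R\to E^d$ such that
\begin{equation}\label{frontier}
\omega(e(t),e(t))=0,\qquad\omega(e(t),e'(t))=I .
\end{equation}
Then $e(t)$ is a basis of a Lagrangian subspace $\Lambda(t)$. The {\em frise} of $e$ is
$$
A(s,t)=\omega(e(s),e(t)).
$$
The corank of $A(s,t)$ is $\dim\Lambda(s)\cap\Lambda(t)$, and $A(s,s+r)=rI+O(r^2)$. We denote by $\sigma_1\ge\dots\ge\sigma_d$ the singular values of $A(s,t)$.

The frontier is {\em closed} if $e(t+\pi)=e(t)Q(t)$ with $Q(t)$ orthogonal. The $\sigma_i$ are then $\pi$-periodic in $s$ and in $t$. A closed frontier, or its frise, is {\em of type $a$} if $A(s,t)$ is invertible whenever $t-s\notin\frac\pi2\Z$ and has corank $a$ whenever $t-s=\frac\pi2$. The curve of Section 2 is a frontier of order 1 and type 0.

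Each $v\in SM$ defines a frontier. Let $E$ be the space of normal Jacobi fields along the geodesic with initial vector $v$, with $\omega(Y,Z)=\langle Y,Z'\rangle-\langle Y',Z\rangle$. Choose a parallel orthonormal normal frame $N_1,\dots,N_d$, and let $e_i(t)\in E$ be the field which vanishes at $t$ and has derivative $N_i(t)$ there. Then $\omega(Y,e_j(t))=\langle Y(t),N_j(t)\rangle$, which gives Eq.~(\ref{frontier}). The frise $A_v$ is the Jacobi tensor, so that
\begin{equation}\label{density}
|\det A_v(s,t)|=J(\varphi_sv,t-s)\qquad(s<t).
\end{equation}
If $R_v=R(\cdot,v)v$ is the Jacobi operator on $v^\perp$, then $A_v(0,r)=rI-\frac{r^3}6R_v+O(r^4)$. Hence
\begin{equation}\label{curv}
R_v=\lim_{r\to0}\frac3{r^4}\big(r^2I-A_v(0,r)^TA_v(0,r)\big).
\end{equation}

For a function $G(s,t)$ which is $\pi$-periodic in each variable, let
$$
\langle G\rangle_r=\frac1\pi\int_0^\pi G(u,u+r)\,du .
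$$

\begin{theorem}
Let $A$ be a frise of order $d$ and type $a$. Then
$$
\langle\log|\det A|\rangle_r\ge\log(\sin^dr\,\cos^ar)\qquad(0<r<\pi/2).
$$
Suppose that equality holds for one $r$. Then for all $s$ and all $r\in(0,\pi/2)$, the singular values of $A(s,s+r)$ are $\sin r$, taken $d-a$ times, and $\sin r\cos r$, taken $a$ times.
\end{theorem}

Theorem 3 is proved in Section 5.

\section{Properties of frises}

\subsection{The unimodular rule and subadditive functions}

\begin{lemma}
Wherever the frise $A$ is invertible,
\begin{equation}\label{rule}
\partial_s\partial_tA-(\partial_sA)A^{-1}(\partial_tA)=(A^{-1})^T .
\end{equation}
Consequently, for any positive numbers $m_1,\dots,m_d$,
\begin{equation}\label{tangent}
\partial_s\partial_t\log|\det A|=\sum_{i=1}^d\frac1{\sigma_i^2}\ \ge\ \sum_{i=1}^d\frac1{m_i^2}\Big(1-2\log\frac{\sigma_i}{m_i}\Big),
\end{equation}
with equality if and only if $\sigma_i=m_i$ for all $i$.
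\end{lemma}

For $d=1$, Eq.~(\ref{rule}) is the rule of Section 2.

\medskip\Proof
Since $A$ is invertible, $e(s)$ and $e(t)$ together form a basis of $E$. Write
$$
e'(s)=e(s)\alpha+e(t)\beta,\qquad e'(t)=e(s)\gamma+e(t)\delta
$$
with $d\times d$ matrices $\alpha,\beta,\gamma,\delta$. By Eq.~(\ref{frontier}), $A\beta=I$ and $-A^T\gamma=I$. Therefore
$$
\partial_sA=\alpha^TA,\qquad\partial_tA=A\delta,\qquad\partial_s\partial_tA=\alpha^TA\delta-\beta^TA^T\gamma=\alpha^TA\delta+(A^{-1})^T .
$$
This proves Eq.~(\ref{rule}). It follows that
$$
\partial_s\partial_t\log|\det A|=\partial_s\tr(A^{-1}\partial_tA)=\tr\big(A^{-1}(A^{-1})^T\big)=\sum_i\sigma_i^{-2}.
$$
Finally apply $x\ge1+\log x$ to $x=m_i^2/\sigma_i^2$.
\eop

If $G$ is smooth and $\pi$-periodic in each variable, then $\frac1\pi\int_0^\pi G(s+u,t+u)\,du=\langle G\rangle_{t-s}$. Differentiating in $s$ and $t$ gives
\begin{equation}\label{mean}
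\langle\partial_s\partial_tG\rangle_r=-\frac{d^2}{dr^2}\langle G\rangle_r .
\end{equation}
This only requires $G$ to be smooth near the diagonal $t-s=r$.

\begin{lemma}
Let $w$ be continuous and positive on $(0,\ell)$, and let $\psi$ be a $C^2$ function on $(0,\ell)$ with $\psi''\le w\psi$.

\noindent(i) If $\liminf\psi\ge0$ at both ends of the interval, then $\psi\ge0$.

\noindent(ii) If $\psi\ge0$ and $\psi$ vanishes at one point, then $\psi=0$.
\end{lemma}

\Proof
(i) Otherwise $\psi$ has a negative interior minimum, at which $0\le\psi''\le w\psi<0$.

(ii) At a zero $r_0$ one has also $\psi'(r_0)=0$. Let $m$ and $W$ be the maxima of $\psi$ and $w$ on $[r_0-\varepsilon,r_0+\varepsilon]$. Taylor's formula gives $m\le Wm\varepsilon^2/2$, so $m=0$ for small $\varepsilon$. Thus the zero set of $\psi$ is open and closed.
\eop

\subsection{Singular diagonals and reduction}

For $\xi\in E$, let $y_\xi(t)\in\R^d$ be the vector with coordinates $\omega(\xi,e_j(t))$. The rows of $A(s,t)$ are the $y_{e_i(s)}(t)$, and $y_\xi(t)=0$ if and only if $\xi\in\Lambda(t)$. For $x\in\R^d$, the definition and Eq.~(\ref{frontier}) give
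\begin{equation}\label{y}
\omega(\xi,e(t)x)=y_\xi(t)\cdot x,\qquad\mbox{and}\qquad y_\xi'(t)=x\ \mbox{ if }\ \xi=e(t)x .
\end{equation}

\begin{lemma}
If $A(s,t_0)$ has corank $a$, then $t\mapsto\det A(s,t)$ vanishes at $t_0$ to order exactly $a$.
\end{lemma}

\Proof
Take a basis $\xi_1,\dots,\xi_d$ of $\Lambda(s)$ whose first $a$ elements span $\Lambda(s)\cap\Lambda(t_0)$, and write $\xi_i=e(t_0)x_i$ for $i\le a$. Up to a nonzero constant, $\det A(s,t)$ is the determinant of the $y_{\xi_i}(t)$. After division by $(t-t_0)^a$, the latter tends to the determinant of
$$
x_1,\dots,x_a,\ y_{\xi_{a+1}}(t_0),\dots,y_{\xi_d}(t_0).
$$
Each of these two groups of vectors is linearly independent. The groups are orthogonal to each other, because $y_{\xi_j}(t_0)\cdot x_i=\omega(\xi_j,\xi_i)=0$. Hence the limit is nonzero.
\eop

\begin{lemma}
Let $A$ be a frise of order $d$ and type $a$, with $b=d-a\ge1$. There is a smooth family of $d\times b$ matrices $X(t)$ with orthonormal columns such that
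$$
B(s,t)=X(s)^TA(s,t)X(t)
$$
is a frise of order $b$ and type $0$.
\end{lemma}

\Proof

\Step1 Let $K=\Lambda(0)\cap\Lambda(\pi/2)$, an isotropic subspace of dimension $a$. Since the frontier is closed and of type $a$, we have $K\subset\Lambda(t)$ for $t\in\frac\pi2\Z$, and $K\cap\Lambda(t)=0$ for all other $t$.

Let $Y(t)$ be the $d\times a$ matrix with columns $y_\xi(t)$, where $\xi$ runs through a basis of $K$. It vanishes on $\frac\pi2\Z$ and has rank $a$ elsewhere. So $Z(t)=Y(t)/\sin2t$ is smooth on $\R$. For $t\in\frac\pi2\Z$, Eq.~(\ref{y}) shows that the columns of $Z(t)=\pm\frac12Y'(t)$ span $\{x: e(t)x\in K\}$. Thus $Z(t)$ has rank $a$ for all $t$.

Let $H(t)\subset\R^d$ be the orthogonal complement of the columns of $Z(t)$. Choose an orthonormal basis $X(t)$ of $H(t)$ which is smooth in $t\in\R$, and put $f(t)=e(t)X(t)$. Let $F(t)\subset\Lambda(t)$ be the span of $f(t)$. We have just seen that
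\begin{equation}\label{split}
\Lambda(t)=K\oplus F(t)\qquad(t\in\tfrac\pi2\Z).
\end{equation}

\Step2 By Eq.~(\ref{y}), $F(t)$ lies in the $\omega$-orthogonal $K^\perp$ of $K$ for all $t$. The space $K^\perp/K$ is symplectic of dimension $2b$. By Eq.~(\ref{frontier}),
$$
\omega(f(t),f(t))=0,\qquad\omega(f(t),f'(t))=X(t)^TX(t)=I .
$$
So the image $\bar f$ of $f$ in $K^\perp/K$ is a frontier of order $b$, and its frise is $B$.

This frontier is closed. Indeed $e(t+\pi)=e(t)Q(t)$ gives $Z(t+\pi)=Q(t)^TZ(t)$. Hence $Q(t)X(t+\pi)$ is another orthonormal basis of $H(t)$, and $f(t+\pi)=e(t)Q(t)X(t+\pi)$ differs from $f(t)$ by an orthogonal matrix.

\Step3 We show that $B(0,t)$ is invertible for $0<t<\pi$. Let $\xi\in F(t)$ be $\omega$-orthogonal to $F(0)$. It is also orthogonal to $K$, hence to $\Lambda(0)$ by Eq.~(\ref{split}). Therefore $\xi\in\Lambda(0)\cap\Lambda(t)$. If $t\ne\pi/2$, this space is zero. If $t=\pi/2$, then $\xi\in K\cap F(\pi/2)$, which is zero by Eq.~(\ref{split}).

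\Step4 Choose coordinates $(p,q)\in\R^b\times\R^b$ on $K^\perp/K$ in which the symplectic form is $p\cdot\tilde q-q\cdot\tilde p$ and $\bar f(0)$ spans $\{p=0\}$. By Step 3, for $0<t<\pi$ we may write $\bar f(t)=(P(t),S(t)P(t))$ with $P(t)$ invertible. Eq.~(\ref{frontier}) says that $S$ is symmetric and that $P^TS'P=I$. So $S'$ is positive definite, and
$$
B(s,t)=P(s)^T\big(S(t)-S(s)\big)P(t)
$$
is invertible for $0<s<t<\pi$. By Step 3, periodicity and the relation $B(t,s)=-B(s,t)^T$, it follows that $B(s,t)$ is invertible whenever $t-s\notin\pi\Z$.
\eop

\section{Proof of Theorem 3}

\noindent Step 1. Consider first a frise $B$ of order $b$ and type 0, and put
$$
\chi(r)=\langle\log|\det B|\rangle_r-b\log\sin r\qquad(0<r<\pi).
$$
Apply Eq.~(\ref{tangent}) on the diagonal $t-s=r$ with all $m_i=\sin r$, and take the mean. By Eq.~(\ref{mean}) and $(\log\sin r)''=-1/\sin^2r$, we get $\chi''\le2\chi/\sin^2r$.

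Since $B(s,s+r)=rI+O(r^2)$ for small $r$ of either sign, and $|\det B|$ is $\pi$-periodic, $\chi$ tends to 0 at $0$ and at $\pi$. Lemma 2 gives $\chi\ge0$.

\Step2 Now let $A$ be of order $d$ and type $a$, and let $b=d-a$. For $0<r<\pi/2$, define
$$
\psi(r)=\langle\log|\det A|\rangle_r-\log(\sin^dr\cos^ar),\qquad
\tau(r)=\langle\log(\sigma_1\cdots\sigma_b)\rangle_r-b\log\sin r .
$$
The function $\psi$ is smooth; we shall not differentiate $\tau$.

We claim that $\tau\ge0$. If $b=0$, then $\tau=0$. Otherwise take $B$ as in Lemma 4. The determinant of $X(s)^TA(s,t)X(t)$ is a matrix coefficient, between two unit vectors, of the $b$-th exterior power of $A(s,t)$. This exterior power has operator norm $\sigma_1\cdots\sigma_b$. Hence $|\det B|\le\sigma_1\cdots\sigma_b$, and $\tau\ge\chi\ge0$ by Step 1.

\Step3 Apply Eq.~(\ref{tangent}) to $A$ on the diagonal $t-s=r$, with
$$
m_1=\dots=m_b=\sin r,\qquad m_{b+1}=\dots=m_d=\sin r\cos r .
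$$
For this choice,
$$
\sum_i\frac1{m_i^2}=\frac d{\sin^2r}+\frac a{\cos^2r}=-\big(\log(\sin^dr\cos^ar)\big)'' .
$$
The sum of the means $\langle\log(\sigma_i/m_i)\rangle_r$ is $\tau$ over $i\le b$, and $\psi-\tau$ over $i>b$. Taking the mean of Eq.~(\ref{tangent}) and using Eq.~(\ref{mean}), we therefore obtain
\begin{equation}\label{key}
\psi''\ \le\ \frac{2\tau}{\sin^2r}+\frac{2(\psi-\tau)}{\sin^2r\cos^2r}
\ =\ \frac{2\psi}{\sin^2r\cos^2r}-\frac{2\tau}{\cos^2r}
\ \le\ \frac{2\psi}{\sin^2r\cos^2r}.
\end{equation}
The last inequality is Step 2.

\Step4 As $r\to0$, $\psi$ tends to 0. By Lemma 3 and Taylor's formula, the function $\det A(s,s+r)/\cos^ar$ is smooth in $(s,r)$ and nowhere zero near $r=\pi/2$. So $\psi$ extends smoothly to $\pi/2$. By Eq.~(\ref{key}), $\psi\ge\frac12\psi''\sin^2r\cos^2r$, whence $\psi(\pi/2)\ge0$. Lemma 2(i) now gives $\psi\ge0$, which is the required inequality.

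\Step5 If $\psi$ vanishes at one point of $(0,\pi/2)$, then $\psi=0$ by Lemma 2(ii). Both inequalities in Eq.~(\ref{key}) are then equalities for every $r$. The first is the mean of the inequality (\ref{tangent}) between continuous functions of $s$, so (\ref{tangent}) is an equality for every $s$. By Lemma 1, $\sigma_i=m_i$ for all $i$.
\eop

\section{Proof of Theorem 1}

\noindent Step 1. Let $v\in SM$. Since $\varphi_\pi$ is the identity, so is its differential, and every normal Jacobi field along the geodesic of $v$ is $\pi$-periodic. The frame $N(t+\pi)$ differs from $N(t)$ by an orthogonal matrix. Hence the frontier of $v$ is closed.

As $\inj M=\pi/2$, the matrix $A_v(s,t)$ is invertible for $0<|t-s|<\pi/2$. By periodicity, it is invertible whenever $t-s\notin\frac\pi2\Z$. For $t-s=\pi/2$ its corank is the index $a$. Thus $A_v$ is of type $a$.

\Step2 Let $0<r<\pi/2$. By the invariance of $\mu$, Eq.~(\ref{density}), Jensen's inequality and Theorem 3,
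$$
\int_{SM}J(v,r)\,d\mu=\int_{SM}\langle|\det A_v|\rangle_r\,d\mu
\ \ge\int_{SM}\exp\langle\log|\det A_v|\rangle_r\,d\mu\ \ge\ \sin^dr\cos^ar .
$$
Every ball of radius $\pi/2$ has volume $\Vol M$. So Eq.~(\ref{polar}) gives $\Vol M\ge V(n,a)$.

\Step3 Assume from now on that $\Vol M=V(n,a)$. By continuity, equality holds in Theorem 3 for every $v$ and $r$. Hence $A_v(0,r)^TA_v(0,r)$ has the eigenvalues
$$
\sin^2r=r^2-\tfrac13r^4+O(r^6),\qquad\sin^2r\cos^2r=r^2-\tfrac43r^4+O(r^6),
$$
with multiplicities $d-a$ and $a$. By Eq.~(\ref{curv}), every Jacobi operator $R_v$ has the eigenvalue 1 with multiplicity $d-a$ and the eigenvalue 4 with multiplicity $a$.

\Step4 Fix $v$ and write $R(t)=R_{\varphi_tv}$. Let $Y$ be a normal Jacobi field vanishing at $0$ and $\pi/2$. Integration by parts gives
$$
0=\int_0^{\pi/2}\big(|Y'|^2-4|Y|^2\big)\,dt+\int_0^{\pi/2}\big\langle(4I-R(t))Y,Y\big\rangle\,dt .
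$$
The first integral is nonnegative by Wirtinger's inequality, and the second by Step 3. So both vanish. It follows that $Y(t)=(\sin2t)P(t)$ on $[0,\pi/2]$, where $P$ is parallel and $R(t)P(t)=4P(t)$.

These fields $Y$ form a space of dimension $a$, so the corresponding vectors $P(t)$ fill the eigenspace of $R(t)$ for the eigenvalue 4. This eigenspace is thus parallel on $[0,\pi/2]$, and so is $R(t)$. Consequently
$$
A_v(0,r)=R_v^{-1/2}\sin\big(rR_v^{1/2}\big)\qquad(0\le r\le\pi/2).
$$
Since $R_{-v}=R_v$, the metric in normal coordinates at any point is invariant under $x\mapsto-x$. Hence $M$ is locally symmetric.

\Step5 The universal cover $\tilde M$ is a symmetric space of positive curvature, and so it is compact of rank one. Its Jacobi operators have the eigenvalues found in Step 3.

If $a\ge1$, its maximal curvature is 4, its diameter is $\pi/2$ and its volume is $V(n,a)=\Vol M$. Hence $M=\tilde M$. If $a=0$, then $\tilde M$ is the unit sphere, of volume $2V(n,0)$. So $M$ is its quotient by a free isometric involution, which can only be the antipodal map.
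\eop

\section{Proof of Theorem 2}

Here the frises need not be closed, and $\mu$ takes the place of the mean over a period.

\Step1 Let $L(r)=\int_{SM}\log J(v,r)\,d\mu$. It is smooth for $r$ between 0 and the conjugate radius. By Eq.~(\ref{density}) and the invariance of $\mu$,
$$
\int_{SM}\log|\det A_v(s,t)|\,d\mu=L(t-s).
$$
Apply $\partial_s\partial_t$ at $(s,t)=(0,r)$, and use Eq.~(\ref{tangent}) with all $m_i=s_\rho(r)$. Since $(\log s_\rho)''=-s_\rho^{-2}$, the function $\psi_\rho=L-d\log s_\rho$ satisfies
\begin{equation}\label{open}
\psi_\rho''\le2\psi_\rho/s_\rho^2\qquad(0<r<\rho).
\end{equation}

\Step2 As $r\to0$, $\psi_\rho$ tends to 0. If $\rho$ is strictly less than the conjugate radius, then $L$ is finite at $\rho$, so $\psi_\rho\to+\infty$ as $r\to\rho$. Lemma 2(i) gives $\psi_\rho\ge0$. Letting $\rho$ increase to the conjugate radius, we obtain the same inequality in the remaining case.

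By Jensen's inequality, $\int_{SM}J(v,r)\,d\mu\ge s_\rho(r)^d$. The bound for balls follows from Eq.~(\ref{polar}).

\Step3 Equality in either assertion forces $\psi_\rho$ to vanish at some point of $(0,\rho)$, hence everywhere by Lemma 2(ii). Then (\ref{open}) is an equality. By Lemma 1, all singular values of $A_v(0,r)$ equal $s_\rho(r)$, for all $v$ and $r$. By Eq.~(\ref{curv}), $R_v=(\pi/\rho)^2I$. The converse is clear.
\eop

Since $s_\rho(r)$ increases with $\rho$, we obtain a refinement of Berger's inequality which is sharp for two different spaces.

\begin{corollary}
If $\rho$ is the conjugate radius of $M$, then
$$
\Vol M\ge|S^d|\int_0^{\inj M}s_\rho(u)^d\,du,
$$
with equality if and only if $M$ is a round sphere or a round real projective space.
\end{corollary}

\Proof
Apply Theorem 2 with $r=\inj M\le\rho$, noting that no ball has volume greater than $\Vol M$. In case of equality, $M$ has constant curvature and every ball of radius $\inj M$ has full measure. So $M$ is a Blaschke manifold of constant curvature, and Corollary 1 applies. Both spaces do give equality.
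\eop

\section{Appendix: the compact symmetric spaces of rank one}

All spaces are scaled to have diameter $\pi/2$. The Jacobi operator has the eigenvalue 4 with multiplicity $a$ and the eigenvalue 1 with multiplicity $n-1-a$, so that $J(v,r)=\sin^{n-1}r\cos^ar$.
$$
\begin{array}{l|ccccc}
\mbox{model}&S^n&\mathbf{RP}^n&\mathbf{CP}^m&\mathbf{HP}^m&\mathbf{OP}^2\\ \hline
\mbox{dimension}&n&n&2m&4m&16\\
\mbox{index }a&n-1&0&1&3&7\\
V(n,a)&2^{-n}|S^n|&\frac12|S^n|&\pi^m/m!&\pi^{2m}/(2m+1)!&6\pi^8/11!
\end{array}
$$

\begin{thebibliography}{SSW}

\bibitem[ARS]{ARS} I. Assem, C. Reutenauer, D. Smith, Frises, arXiv preprint (2009); published as Friezes, Adv. Math. 225 (2010).

\bibitem[Be]{Be} M. Berger, Une borne inf\'erieure pour le volume d'une vari\'et\'e riemannienne en fonction du rayon d'injectivit\'e, Ann. Inst. Fourier 30 (1980).

\bibitem[BK]{BK} M. Berger, J. L. Kazdan, A Sturm--Liouville inequality with applications to an isoperimetric inequality for volume in terms of injectivity radius, and to wiedersehen manifolds, in: General Inequalities 2, Birkh\"auser, 1980.

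\bibitem[Bes]{Bes} A. L. Besse, Manifolds all of whose geodesics are closed, Springer, 1978.

\bibitem[C]{C} C. B. Croke, Curvature free volume estimates, Invent. Math. 76 (1984).

\bibitem[CK]{CK} C. B. Croke, M. Katz, Universal volume bounds in Riemannian manifolds, Surveys in Differential Geometry 8 (2003).

\bibitem[G]{G} L. W. Green, Auf Wiedersehensfl\"achen, Ann. of Math. 78 (1963).

\bibitem[M]{M} B. McKay, Summary of progress on the Blaschke conjecture, ICCM Notices 3 (2015).

\bibitem[O]{O} V. Ogranovich, The regular polygon minimizes the ratio of Pl\"ucker coordinates on the positive Grassmannian, arXiv preprint.

\bibitem[OT]{OT} V. Ovsienko, S. Tabachnikov, Coxeter's frieze patterns and discretization of the Virasoro orbit, J. Geom. Phys. 87 (2015).

\bibitem[R1]{R1} A. G. Reznikov, The volume of certain manifolds with closed geodesics, Ukrain. Geom. Sb. 28 (1985).

\bibitem[R2]{R2} A. G. Reznikov, The weak Blaschke conjecture for $\mathbf{HP}^n$, Dokl. Akad. Nauk SSSR 283 (1985).

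\bibitem[R3]{R3} A. G. Reznikov, The weak Blaschke conjecture for $\mathbf{CP}^n$, Invent. Math. 117 (1994).

\bibitem[SSW]{SSW} K. Shankar, R. Spatzier, B. Wilking, Spherical rank rigidity and Blaschke manifolds, Duke Math. J. 128 (2005).

\bibitem[Sz]{Sz} Z. I. Szab\'o, The Lichnerowicz conjecture on harmonic manifolds, J. Differential Geom. 31 (1990).

\bibitem[T]{T} S. Tabachnikov, Variations on R. Schwartz's inequality for the Schwarzian, Discrete Comput. Geom. 46 (2011).

\bibitem[We]{We} A. Weinstein, On the volume of manifolds all of whose geodesics are closed, J. Differential Geom. 9 (1974).

\bibitem[Wi]{Wi} B. Wilking, A duality theorem for Riemannian foliations in nonnegative sectional curvature, Geom. Funct. Anal. 17 (2007).

\bibitem[Y1]{Y1} C. T. Yang, Odd-dimensional wiedersehen manifolds are spheres, J. Differential Geom. 15 (1980).

\bibitem[Y2]{Y2} C. T. Yang, Any Blaschke manifold of the homotopy type of $\mathbf{CP}^n$ has the right volume, Pacific J. Math. 151 (1991).

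\end{thebibliography}

\end{document}
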